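\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Concave equations without rotation invariance]{Concave elliptic equations without rotation invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for concave degenerate elliptic equations, in particular for $P(u_{xx})=g^m$ with $P$ a hyperbolic polynomial. No symmetry of the equation is assumed, and the domain is only required to admit a barrier. For every complete $P$ the solution is $C^{1,\alpha}$ up to the boundary. With zero boundary data it is $C^{1,1}$, and it is smooth if $g>0$. For general boundary data the $C^{1,\alpha}$ result is optimal, even if $g=1$ and all the data are polynomials.
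\end{abstract}

\maketitle

\section{Introduction}

This article grew out of \cite{Dong}, \cite{Kr95} and \cite{CNS}. We are interested in the Dirichlet problem for the equation
\begin{equation}\label{eqP}
P(u_{xx})=g^m,\qquad g\ge0,
\end{equation}
where $P$ is a hyperbolic polynomial of degree $m$ on the space of symmetric matrices, and more generally for the Bellman equation
\begin{equation}\label{eqB}
\inf_{\omega}\{a^{ij}(\omega)u_{x^ix^j}+f(\omega,x)\}=0,\qquad a(\omega)\ge0 .
\end{equation}

The best understood case is that of $P=P_m$, the $m$th elementary symmetric function of the eigenvalues. For $g>0$, L. Caffarelli, L. Nirenberg and J. Spruck \cite{CNS} proved that the solution is smooth if the domain is strictly $(m-1)$-convex. For $g\ge0$, solvability in $C^{1,1}$ is due to N.V. Krylov \cite{payoff,athm,Kr95}; see also \cite{ITW}. The power of $g$ was lowered to $m-1$ in \cite{GTW} for the Monge-Amp\`ere equation, by H. Dong \cite{Dong} for zero boundary data, and recently in \cite{Lyu} for $m=2$.

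In non-convex domains these results depend on the rotation invariance of $P_m$, which enters the estimate of the mixed second derivatives on the boundary. In \cite{CNS} the equation is differentiated along a rotation. Krylov's general theorem on Bellman equations has instead a structural hypothesis, Assumption 1.2 (d) of \cite{athm}, and this is the hypothesis used in \cite{Dong}. Krylov verified it for uniformly convex domains, for rotation invariant equations, and for the complex Monge-Amp\`ere equation.

Continuous solutions exist in much greater generality. F.R. Harvey and H.B. Lawson \cite{HL09} showed that a strict convexity condition on the boundary, adapted to the equation, is enough; regularity in their framework is discussed in \cite{PR}. As far as we know, under this condition alone no estimate beyond the Lipschitz one was available for \eqref{eqP} or \eqref{eqB}, even with $g=1$ and zero boundary data.

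Our purpose is to find the regularity which holds in this generality. For a complete polynomial $P$ (Definition \ref{defP}) the answer is as follows.
\begin{itemize}
\item[(a)] The solution always belongs to $C^{1,\alpha}(\bar D)$ for some $\alpha>0$.
\item[(b)] With zero boundary data it belongs to $C^{1,1}(\bar D)$. If the data are smooth and $g>0$, it is smooth.
\item[(c)] For general boundary data (a) cannot be improved. Given any $\alpha>0$, the equation $(u_{x^1x^1}+u_{x^2x^2})u_{x^3x^3}=1$ has a solution with polynomial data which is not in $C^{1,\alpha}(\bar D)$.
\end{itemize}
So the theorems of Caffarelli, Nirenberg and Spruck and of Krylov need no symmetry when the boundary data vanish, and in general they are false without it. We also give a necessary and sufficient condition for smoothness. It yields classical solvability of $u_{x^1x^1}\cdots u_{x^dx^d}=1$ with arbitrary smooth boundary data in every dimension. The case $d=2$ is due to C. Mooney and O. Savin \cite{MS}.

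We use Krylov's idea \cite{Kr83,athm} of dividing the solution by a defining function $\psi$ of the domain and treating $\sqrt\psi$ as a coordinate. The barrier condition then becomes a discount factor. It is too weak for a Lipschitz estimate of the quotient, but the doubling method of \cite{IL} gives a H\"older estimate. For the mixed derivatives we use a barrier argument with squares of first derivatives, as in \cite{CKNS}. By itself it only bounds their maximum $M$ by $NM$. The H\"older estimate allows us to make $N$ small, and this takes the place of the rotations. The examples exploit characteristic boundary points, at which even linear equations may lose regularity \cite{KN}.

The results are stated in Section \ref{main}. The H\"older estimate is proved in Section \ref{holder}. Section \ref{prelim} introduces approximating equations, for which we obtain interior estimates in Section \ref{interior} and boundary estimates in Section \ref{boundary}. Hyperbolic polynomials are treated in Section \ref{hyper} and the examples in Section \ref{examples}.

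We end with some notation. The space of symmetric $d\times d$ matrices is $\bS^d$. We write $u_x$ and $u_{xx}$ for the gradient and the Hessian, and $u_{(\xi)}=u_x\cdot\xi$. The letters $N$ and $c$ stand for positive constants determined by the data, which may change from line to line.

\section{The Setting and Main Results}\label{main}

Let $D\subset\bR^d$ be a bounded domain and let $\psi,\phi\in C^3(\bR^d)$, where
$$
\psi>0\ \text{in }D,\qquad \psi=0\ \text{and}\ \psi_x\ne0\ \text{on }\partial D .
$$
We consider the problem
\begin{equation}\label{eqF}
F(u_{xx},x)=0\ \text{in }D,\qquad u=\phi\ \text{on }\partial D .
\end{equation}
Solutions are continuous viscosity solutions \cite{CIL}, and subsolutions satisfy $F\ge0$. Fix numbers $0<\delta\le1\le K$.

\begin{assumption}\label{ass1}
There is a compact convex set $A\subset\bS^d$ of nonnegative matrices with $\Tr a\le K$ such that
\begin{equation}\label{struct}
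F(w,x)-F(w',x')\le\max_{a\in A}\Tr a(w-w')+K|x-x'|
\end{equation}
for all $w,w'\in\bS^d$ and $x,x'\in\bR^d$, and
\begin{equation}\label{barrier}
\Tr a\psi_{xx}\le-\delta\quad\text{in }D\quad\text{for all }a\in A .
\end{equation}
Also, $|F(0,x)|\le K$ and $\|\psi\|_{C^3}\le K$.
\end{assumption}

\begin{assumption}\label{ass2}
The function $F(w,x)-K|x|^2$ is concave in $(w,x)$.
\end{assumption}

Following Krylov, we call $F$ {\em weakly non-degenerate} if
$$
F(w,x)\le\Tr\bar aw+K
$$
for some positive definite matrix $\bar a$ and all $w,x$.

\begin{remark}
For equation \eqref{eqB} with bounded $a(\omega)$ and with $f(\omega,\cdot)$ bounded in $C^{1,1}$, the only real restriction is \eqref{barrier}. Here $A$ is the closed convex hull of the matrices $a(\omega)$. The equation is weakly non-degenerate unless these matrices have a common null vector.
\end{remark}

The first theorem does not require concavity. For uniformly elliptic equations it is Krylov's boundary estimate \cite{Kr83}.

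\begin{theorem}\label{thm1}
Under Assumption \ref{ass1}, problem \eqref{eqF} has a unique solution $u$. The function
$$
v=(u-\phi)/\psi
$$
extends to $\bar D$, and $\|v\|_{C^\alpha(\bar D)}\le N$. Here $\alpha=\delta/N_0(d,K)\le1/2$, and $N$ depends only on $d$, $K$, $\delta$, $\operatorname{diam}D$ and $\|\phi\|_{C^3}$.
\end{theorem}

\begin{theorem}\label{thm2}
Let Assumptions \ref{ass1} and \ref{ass2} hold.

(i) With $\alpha=\delta/N_1(d,K)$ we have
\begin{equation}\label{second}
u(x+h)+u(x-h)-2u(x)\le N|h|^{1+\alpha}
\end{equation}
whenever $x,x\pm h\in\bar D$. If $F$ is weakly non-degenerate, then $u\in C^{1,\alpha}(\bar D)$.

(ii) Suppose that for every $x\in\partial D$ there is $t\in\bR$ such that
\begin{equation}\label{T}
F(\phi_{xx}+v\psi_{xx}+t\,\psi_x\otimes\psi_x,\,x)>0 .
\end{equation}
Then $u_{xx}\le NI$ in $D$ in the sense of distributions. If $F$ is weakly non-degenerate, then $u\in C^{1,1}(\bar D)$.
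\end{theorem}

\begin{definition}\label{defP}
A homogeneous polynomial $P$ of degree $m$ on $\bS^d$ is {\em hyperbolic} if $P(I)>0$ and, for every $w$, all roots of $t\mapsto P(w+tI)$ are real. Let $\Gamma$ be the component of $\{P>0\}$ containing $I$. We always assume that $\Gamma$ contains the positive definite matrices. We call $P$ {\em complete} if $t\mapsto P(I+t\xi\otimes\xi)$ is non-constant for every $\xi\ne0$. The domain $D$ is {\em strictly $P$-convex} if $\psi$ can be chosen with $-\psi_{xx}\in\Gamma$ in $\bar D$.
\end{definition}

These notions are taken from \cite{Ga,HL09,HL13}. For $P_m$, strict $P$-convexity is the usual strict $(m-1)$-convexity. A solution of \eqref{eqP} is always understood to be admissible, that is, $u_{xx}\in\bar\Gamma$ in the viscosity sense. The precise formulation is \eqref{eqF} with $F$ from \eqref{FP}.

\begin{theorem}\label{thm3}
Let $P$ be a complete hyperbolic polynomial, let $D$ be strictly $P$-convex, and let $0\le g\in C^{1,1}(\bar D)$. Let $u$ be the solution of \eqref{eqP} with $u=\phi$ on $\partial D$.

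(i) We have $u\in C^{1,\alpha}(\bar D)$, where $\alpha>0$ is independent of $\phi$.

(ii) If $\phi=0$, then $u\in C^{1,1}(\bar D)$.

(iii) Let $\psi,\phi,g$ be smooth and $g>0$ in $\bar D$. Then $u\in C^\infty(\bar D)$ if and only if for every $x\in\partial D$ there is $t$ such that
\begin{equation}\label{TP}
\phi_{xx}+v\psi_{xx}+t\,\psi_x\otimes\psi_x\in\Gamma .
\end{equation}
This is always the case if $\phi=0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\psi,\phi,g$ be smooth, and let $g>0$ and $\psi_{x^ix^i}<0$ in $\bar D$ for each $i$. Then the problem
$$
u_{x^1x^1}\cdots u_{x^dx^d}=g^d\ \text{in }D,\qquad u=\phi\ \text{on }\partial D
$$
has a unique solution $u\in C^\infty(\bar D)$ with $u_{x^ix^i}>0$ for all $i$.
\end{corollary}

The last theorem shows that these results are sharp.

\begin{theorem}\label{thm4}
Let $d=3$.

(i) Let $P(w)=(w_{11}+w_{22})w_{33}$ and $0<\eta\le1/2$. There are polynomials $\psi$ and $\phi$ such that $D=\{\psi>0\}$ is bounded and strictly $P$-convex, and the solution of \eqref{eqP} with $g=1$ and boundary data $\phi$ is not in $C^{1,\alpha}(\bar D)$ for any $\alpha>\eta$. The same is true with $g=0$.

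(ii) There are an equation \eqref{eqB}, with $f(\omega,\cdot)$ polynomial in $D$, and smooth $\psi,\phi$ satisfying Assumptions \ref{ass1} and \ref{ass2}, such that $u$ is not semiconcave in any neighborhood of a certain interior point of $D$.
\end{theorem}

\begin{remark}
In (i) one can take $\delta=\eta/4$ with $K$ independent of $\eta$. Hence the linear dependence of $\alpha$ on $\delta$ in Theorems \ref{thm1} and \ref{thm2} is of the right order. The equation in (ii) is not weakly non-degenerate. We do not know whether solutions of weakly non-degenerate equations are always $C^{1,1}$ in the interior.
\end{remark}

\section{Estimates of $u$ and $u/\psi$}\label{holder}

In this section we prove Theorem \ref{thm1}. By \eqref{struct}, $F$ is nondecreasing in $w$. By \eqref{struct} and \eqref{barrier},
\begin{equation}\label{strict}
F(w+t\psi_{xx},x)\le F(w,x)-t\delta,\qquad t\ge0,\ x\in\bar D .
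\end{equation}
Thus every subsolution is a uniform limit of strict subsolutions, and the comparison principle holds \cite[Sections 3 and 5.C]{CIL}. For large $N$, the functions $\phi-N\psi$ and $\phi+N\psi$ are a subsolution and a supersolution. Perron's method gives the unique solution, and $|v|\le N$. In the viscosity sense,
\begin{equation}\label{eqv}
F(\psi v_{xx}+\psi_x\otimes v_x+v_x\otimes\psi_x+v\psi_{xx}+\phi_{xx},\,x)=0\quad\text{in }D .
\end{equation}

Put $s=\sqrt\psi$. For $a\in A$ and a function $\Xi(x,y)$ on $D\times D$, define
\begin{align*}
\cL_a\Xi={}&\psi(x)\Tr a\Xi_{xx}+2s(x)s(y)\Tr a\Xi_{xy}+\psi(y)\Tr a\Xi_{yy}\\
&+2a\psi_x(x)\cdot\Xi_x+2a\psi_x(y)\cdot\Xi_y .
\end{align*}
The matrix of the second order coefficients of $\cL_a$ is nonnegative. Let
$$
\Phi(x,y)=|x-y|^2+(s(x)-s(y))^2,\qquad \Theta=\log(K/\psi)\ge0 .
$$

\begin{lemma}\label{lemL}
There is $N_*=N_*(d,K)\ge1$ such that, for all $a\in A$,
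$$
\cL_a\Phi\le N_*\Phi,\qquad \cL_a(\Theta(x)+\Theta(y))\le N_* .
$$
\end{lemma}

\begin{proof}
Put $b=\Tr a\psi_{xx}$ and $\mu=\sqrt a\,\psi_x$. These functions are bounded and Lipschitz continuous. The indices $1$ and $2$ will indicate values at $x$ and $y$. First,
$$
\cL_a|x-y|^2=2(s_1-s_2)^2\Tr a+4a(\psi_x(x)-\psi_x(y))\cdot(x-y)\le N\Phi .
$$
Next, $\cL_as_i=\frac12s_ib_i+\frac34|\mu_i|^2/s_i$, and therefore
\begin{align*}
\cL_a(s_1-s_2)^2={}&(s_1-s_2)(s_1b_1-s_2b_2)+\tfrac12|\mu_1-\mu_2|^2\\
&+\tfrac32(s_1-s_2)\Big(\frac{|\mu_1|^2}{s_1}-\frac{|\mu_2|^2}{s_2}\Big).
\end{align*}
The first two terms are at most $N\Phi$. So is the singular one, because
\begin{align*}
(s_1-s_2)\Big(\frac{|\mu_1|^2}{s_1}-\frac{|\mu_2|^2}{s_2}\Big)
&=|\mu_1|^2+|\mu_2|^2-\frac{s_2}{s_1}|\mu_1|^2-\frac{s_1}{s_2}|\mu_2|^2\\
&\le(|\mu_1|-|\mu_2|)^2 .
\end{align*}
Finally, $\cL_a\Theta_i=-b_i-|\mu_i|^2/\psi_i\le N$.
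\end{proof}

Set $\alpha=\delta/(2N_*)$. Since $t^\alpha$ is concave and increasing,
\begin{equation}\label{Phia}
\cL_a\Phi^\alpha\le\alpha\Phi^{\alpha-1}\cL_a\Phi\le\tfrac\delta2\Phi^\alpha\qquad\text{for }x\ne y .
\end{equation}
We claim that $v(x)-v(y)\le\Lambda\Phi^\alpha$ if $\Lambda$ is large. Suppose not, and put
$$
\Xi=\Lambda\Phi^\alpha+\epsilon(\Theta(x)+\Theta(y)).
$$
There is $\theta>0$ such that, for all small $\epsilon>0$, the supremum of $v(x)-v(y)-\Xi$ is at least $\theta$. As $v$ is bounded and $\Theta\to\infty$ at $\partial D$, it is attained at a point $(x,y)\in D\times D$. Clearly $x\ne y$.

By \cite[Theorem 3.2]{CIL}, there are $X,Y\in\bS^d$ such that $(\Xi_x,X)$ is a limiting superjet of $v$ at $x$, $(-\Xi_y,Y)$ is a limiting subjet of $v$ at $y$, and
$$
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le
\begin{pmatrix}\Xi_{xx}&\Xi_{xy}\\ \Xi_{yx}&\Xi_{yy}\end{pmatrix}+\epsilon I .
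$$
Subtract the two viscosity inequalities for \eqref{eqv} and use \eqref{struct}. Then pair the last matrix inequality with the second order coefficients of $\cL_a$. For some $a\in A$, with $b=\Tr a\psi_{xx}$, we obtain
$$
0\le\cL_a\Xi+b(x)v(x)-b(y)v(y)+N|x-y|+N\epsilon .
$$
Here $b\le-\delta$, $b$ is Lipschitz continuous, $v$ is bounded, and $v(x)-v(y)\ge\theta+\Lambda\Phi^\alpha$. Also $|x-y|\le N\Phi^\alpha$. By Lemma \ref{lemL} and \eqref{Phia},
$$
0\le\big(N-\tfrac\delta2\Lambda\big)\Phi^\alpha-\delta\theta+N\epsilon ,
$$
where $N$ is independent of $\Lambda$ and $\epsilon$. For $\Lambda=2N/\delta$ and small $\epsilon$ this is impossible, and the claim follows. Since
$$
\Phi\le|x-y|^2+|\psi(x)-\psi(y)|\le N|x-y| ,
$$
Theorem \ref{thm1} is proved. \qed

\medskip
For $x_0\in\partial D$ let $\ell_{x_0}(x)=\phi(x_0)+(\phi_x+v\psi_x)(x_0)\cdot(x-x_0)$. Writing $u=\phi+v(x_0)\psi+(v-v(x_0))\psi$, we get
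\begin{equation}\label{taylor}
|u(x)-\ell_{x_0}(x)|\le N|x-x_0|^{1+\alpha},\qquad x\in\bar D .
\end{equation}

\section{Some Preliminary Results}\label{prelim}

In Sections \ref{prelim}--\ref{boundary} both Assumptions \ref{ass1} and \ref{ass2} are in force. We need the following form of the Evans-Krylov theorem \cite{nonlinear,Saf}: if, in addition, all matrices in $A$ are positive definite, then the solution of \eqref{eqF} is in $C^{2,\beta}(\bar D)$ for some $\beta>0$.

Let $F^\epsilon$ be the sum of $\epsilon\Tr w$ and the standard mollification of $F$ in $(w,x)$. For small $\epsilon$ it satisfies our assumptions with $A+\epsilon I$, $2K$ and $\delta/2$ in place of $A$, $K$ and $\delta$. From now on $\alpha$ is the exponent given by Theorem \ref{thm1} for these constants. The corresponding solutions $u^\epsilon$ are in $C^2(\bar D)$, and they are smooth in $D$ by Schauder theory. The functions $v^\epsilon=(u^\epsilon-\phi)/\psi$ are bounded in $C^\alpha(\bar D)$. By the stability and uniqueness of viscosity solutions,
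\begin{equation}\label{conv}
v^\epsilon\to v\quad\text{uniformly in }\bar D .
\end{equation}
We shall obtain estimates independent of $\epsilon$.

Let $L=a^{ij}\partial_{x^i}\partial_{x^j}$, where $a=F^\epsilon_w(u^\epsilon_{xx},x)$. By \eqref{struct} and the convexity of $A$ we have $a\in A+\epsilon I$. Hence
\begin{equation}\label{Lpsi}
L\psi\le-\delta/2,\qquad \Tr a\le2K .
\end{equation}

\begin{lemma}\label{lemlin}
Write $u$ for $u^\epsilon$, and let $\Delta_h^2u(x)=u(x+h)+u(x-h)-2u(x)$. For unit vectors $\xi$ and any $\underline u\in C^2(D)$ we have
\begin{gather}
|Lu_{(\xi)}|\le N,\qquad |u_x|\le N,\label{L1}\\
L(\underline u-u)\ge F^\epsilon(\underline u_{xx},x),\label{L2}\\
Lu_{(\xi)(\xi)}\ge-N,\qquad L\Delta_h^2u\ge-N|h|^2 .\label{L3}
\end{gather}
The last inequality holds in $D_h=\{x:\,x,x\pm h\in D\}$.
\end{lemma}

\begin{proof}
The first inequality in \eqref{L1} comes from differentiating the equation. On $\partial D$ the gradient $u_x=\phi_x+v^\epsilon\psi_x$ is bounded, so the second one follows from \eqref{Lpsi} and the maximum principle. Inequality \eqref{L2} expresses the concavity of $F^\epsilon$ in $w$. By Assumption \ref{ass2} and the equation at $x\pm h$,
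$$
F^\epsilon\big(u_{xx}+\tfrac12\Delta_h^2u_{xx},\,x\big)\ge-N|h|^2 .
$$
Together with \eqref{L2} this gives the second inequality in \eqref{L3}. Letting $h\to0$ gives the first.
\end{proof}

\section{Interior Estimates}\label{interior}

We prove Theorem \ref{thm2} (i). Suppose that $x$ and $x\pm h$ lie in $\bar D$ and one of them lies on $\partial D$. Then \eqref{taylor}, applied to $u^\epsilon$ at that point, gives $|\Delta_h^2u^\epsilon(x)|\le N|h|^{1+\alpha}$. In particular this holds on $\partial D_h$. By \eqref{Lpsi} and \eqref{L3}, the function $\Delta_h^2u^\epsilon-N|h|^2\psi$ satisfies the maximum principle in $D_h$ if $N$ is large. Letting $\epsilon\downarrow0$, we get \eqref{second}.

Now let $F$ be weakly non-degenerate. After a linear change of variables we may assume that $\Delta u\ge-N$ in $D$. Let $\zeta_\rho$ be a radial mollifier supported in the ball of radius $\rho$. The mean value inequality and \eqref{second} give
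$$
-N\rho^2\le u*\zeta_\rho-u\le N\rho^{1+\alpha}\qquad\text{where }\dist(x,\partial D)>\rho .
$$
Put $U_\rho=u*\zeta_\rho*\zeta_\rho$, so that
$$
U_\rho-U_{\rho/2}=(u*\zeta_\rho-u*\zeta_{\rho/2})*(\zeta_\rho+\zeta_{\rho/2}).
$$
Fix $x_1\in D$, let $x_0$ be a nearest point of $\partial D$, and let $8R=|x_1-x_0|$. For $\rho\le R$ and $k=1,2$, the derivatives of order $k$ of $U_\rho-U_{\rho/2}$ are bounded in $B_{4R}(x_1)$ by $N\rho^{1+\alpha-k}$. By \eqref{taylor}, those of $U_R-\ell_{x_0}$ are bounded there by $NR^{1+\alpha-k}$.

We sum over $\rho=2^{-j}R$. To estimate $u_x(x)-u_x(y)$, we use $k=2$ when $\rho>|x-y|$ and $k=1$ otherwise. This gives
$$
|u_x-(\phi_x+v\psi_x)(x_0)|\le NR^\alpha,\qquad [u_x]_{C^\alpha}\le N\quad\text{in }B_{4R}(x_1).
$$
Since $\phi_x+v\psi_x\in C^\alpha(\partial D)$, it follows that $u\in C^{1,\alpha}(\bar D)$. \qed

\section{Boundary Second Order Derivatives}\label{boundary}

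Here we prove Theorem \ref{thm2} (ii). By the monotonicity of $F$, the compactness of $\partial D$ and \eqref{conv}, there are $t,\kappa>0$ such that for all small $\epsilon$
\begin{equation}\label{Tunif}
F^\epsilon(\phi_{xx}+v^\epsilon\psi_{xx}+t\,\psi_x\otimes\psi_x,\,x)\ge4\kappa\quad\text{on }\partial D .
\end{equation}
The constants may now depend on $t$ and $\kappa$. We drop the index $\epsilon$ and put
$$
\tilde u=u-\phi,\qquad \kappa_1=\kappa/(4K).
$$

On $\partial D$ we have $\tilde u_x=v\psi_x$. Hence $v$ is continuously differentiable on $\partial D$; let $p$ be its tangential gradient. Differentiating along $\partial D$, we get $(\tilde u_{xx}-v\psi_{xx})\xi=(p\cdot\xi)\psi_x$ for tangent vectors $\xi$. Therefore
\begin{equation}\label{hess}
u_{xx}=\phi_{xx}+v\psi_{xx}+p\otimes\psi_x+\psi_x\otimes p+\lambda\,\psi_x\otimes\psi_x\quad\text{on }\partial D
\end{equation}
for some function $\lambda$.

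\begin{lemma}\label{lemmixed}
The number $M=\max_{\partial D}|p|$ is bounded independently of $\epsilon$.
\end{lemma}

\begin{proof}
Choose $x_0\in\partial D$ and a unit tangent vector $\xi$ with $p(x_0)\cdot\xi=M$. Let $\nu$ be the inner unit normal at $x_0$. Both $\xi$ and $\nu$ are regarded as constant vectors. Take a number $\eta\in(0,1)$, to be fixed later, and put
$$
\underline u=\phi+(v(x_0)-\eta)\psi+t\psi^2/2 .
$$
By \eqref{Tunif} and \eqref{strict}, $F(\underline u_{xx},x)\ge4\kappa$ at $x_0$. Moreover,
$$
u-\underline u=\psi\,(v-v(x_0)+\eta-t\psi/2).
$$
By Theorem \ref{thm1} there is $r=r(\eta)\in(0,1)$, independent of $\epsilon$ and $x_0$, such that
$$
F(\underline u_{xx},x)\ge2\kappa,\qquad u\ge\underline u\qquad\text{in }D_r:=D\cap B_r(x_0).
$$
We also take $r$ so small that $|v(x)-v(x_0)|\le2M|x-x_0|$ on $\partial D\cap\bar B_r(x_0)$. By \eqref{L2} and \eqref{Lpsi}, the function $B=u-\underline u+\kappa_1|x-x_0|^2$ satisfies
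\begin{equation}\label{B}
LB\le-\kappa,\qquad B\ge\kappa_1|x-x_0|^2\quad\text{in }D_r ,
\end{equation}
while $B(x_0)=0$ and $B_{(\nu)}(x_0)=\eta|\psi_x(x_0)|$.

Suppose that $M\ge r^{-2}$, and consider
$$
W=\psi_{(\nu)}\tilde u_{(\xi)}-\psi_{(\xi)}\tilde u_{(\nu)}+M^{-1}|u_x-u_x(x_0)|^2 .
$$
In the rest of the proof the constants are independent of $\eta$ and $r$. Let $G=a^{ij}u_{x^kx^i}u_{x^kx^j}$. By \eqref{L1} and the Cauchy inequality,
$$
LW\ge-N-N\sqrt G+2M^{-1}G\ge-NM .
$$
On $\partial D$ we have $\psi_{(\nu)}\tilde u_{(\xi)}=\psi_{(\xi)}\tilde u_{(\nu)}$ and $u_x=\phi_x+v\psi_x$. Hence
$$
W\le NM|x-x_0|^2\quad\text{on }\partial D\cap\bar B_r(x_0).
$$
The same bound holds on $D\cap\partial B_r(x_0)$, because there $W\le N\le NMr^2$. By \eqref{B} and the maximum principle, $W\le N_2MB$ in $D_r$, with $N_2$ independent of $\eta$.

Both sides vanish at $x_0$, and \eqref{hess} gives $W_{(\nu)}(x_0)=|\psi_x(x_0)|^2M$. Comparing the normal derivatives, we find
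$$
|\psi_x(x_0)|\,M\le N_2\,\eta\,M .
$$
This is impossible if we fix $\eta<\min_{\partial D}|\psi_x|/N_2$. Thus $M\le r(\eta)^{-2}$.
\end{proof}

It remains to bound $\lambda$ in \eqref{hess} from above. We have
$$
p\otimes\psi_x+\psi_x\otimes p\ge-\kappa_1I-\kappa_1^{-1}M^2\,\psi_x\otimes\psi_x .
$$
If $\lambda\ge t+M^2/\kappa_1$ at some point of $\partial D$, then by \eqref{Tunif} and \eqref{struct} we have at this point
$$
0=F(u_{xx},x)\ge4\kappa-2K\kappa_1>0 ,
$$
a contradiction. So $u_{xx}\le NI$ on $\partial D$. By \eqref{L3}, \eqref{Lpsi} and the maximum principle, a bound of the same form holds in $D$.

Letting $\epsilon\downarrow0$ gives the first assertion of Theorem \ref{thm2} (ii). In the weakly non-degenerate case we also have $\Tr\bar au_{xx}\ge-K$. The two inequalities together bound $u_{xx}$, and the theorem is proved. \qed

\section{Proof of Theorem \ref{thm3} and Corollary \ref{cor}}\label{hyper}

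By G\aa rding's theory \cite{Ga,HL13}, $\Gamma$ is a convex cone and $P^{1/m}$ is concave in $\Gamma$. Since $P^{1/m}$ is homogeneous of degree one, it follows that $P(w+w')\ge P(w)$ for $w,w'\in\bar\Gamma$, and that
\begin{equation}\label{garding}
\Tr P'(\omega)w\ge mP^{1-1/m}(\omega)P^{1/m}(w),\qquad\omega\in\Gamma,\ w\in\bar\Gamma ,
\end{equation}
where $P'$ is the gradient of $P$.

If $w\in\Gamma$, then $w-cI\in\Gamma$ for some $c>0$. Hence completeness gives
\begin{equation}\label{infty}
P(w+t\xi\otimes\xi)\ge P(cI+t\xi\otimes\xi)\to\infty\quad\text{as }t\to\infty,\qquad\xi\ne0 .
\end{equation}
A concave function of $t\ge0$ which tends to infinity has a positive derivative at $0$. So $P'(w)$ is positive definite for $w\in\Gamma$.

We reduce \eqref{eqP} to a Bellman equation in the same way as in \cite{Kr95,Dong}. Extend $g$ to a function in $C^{1,1}(\bR^d)$, and for $\omega\in\Gamma$ put
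$$
a(\omega)=\frac{P'(\omega)}{\Tr P'(\omega)},\qquad
k(\omega)=\frac{mP^{1-1/m}(\omega)}{\Tr P'(\omega)} .
$$
By \eqref{garding} with $w=I$, the function $k$ is bounded. Define
\begin{equation}\label{FP}
F(w,x)=\inf_{\omega\in\Gamma}\{\Tr a(\omega)w-k(\omega)g(x)\}.
\end{equation}

Let $x\in\bar D$, $w\in\bar\Gamma$ and $P(w)=g^m(x)$. Then $F(w,x)\ge0$ by \eqref{garding}. For $\omega=w+tI$, the expression in braces equals $k(\omega)(P^{1/m}(\omega)-g(x))-t$, which tends to zero as $t\downarrow0$. Thus $F(w,x)=0$. Every line parallel to $I$ contains exactly one such $w$, and $F(w+tI,x)=F(w,x)+t$. Consequently,
\begin{align*}
F(w,x)=0&\iff w\in\bar\Gamma,\ P(w)=g^m(x),\\
F(w,x)>0&\iff w\in\Gamma,\ P(w)>g^m(x).
\end{align*}
In particular, by \eqref{infty}, conditions \eqref{T} and \eqref{TP} are equivalent.

For small $\delta$ we have $-\psi_{xx}-\delta I\in\Gamma$ in $\bar D$, and then \eqref{garding} gives \eqref{barrier}. So Assumptions \ref{ass1} and \ref{ass2} hold. Since $a(I)$ is positive definite, $F$ is weakly non-degenerate. Assertion (i) now follows from Theorem \ref{thm2} (i).

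Let $\phi=0$. If $g\equiv0$, then $u\equiv0$. Otherwise $\Tr a(I)u_{xx}\ge k(I)g$. We compare $u$ with the solution of the corresponding linear equation and apply Hopf's lemma, obtaining $v<0$ on $\partial D$. Then $v\psi_{xx}\in\Gamma$ on $\partial D$, so \eqref{TP} holds with $t=0$. Theorem \ref{thm2} (ii) gives assertion (ii).

To prove (iii), first assume \eqref{TP}. Then $u\in C^{1,1}(\bar D)$. Since $g>0$, almost everywhere $u_{xx}$ lies in a compact subset $\Gamma_0$ of $\Gamma$. The infimum in \eqref{FP} for $w=u_{xx}$ is attained at $\omega=u_{xx}$. So $u$ solves almost everywhere the uniformly elliptic equation obtained by restricting $\omega$ to $\Gamma_0$. By uniqueness for this equation and the Evans-Krylov theorem, $u\in C^{2,\beta}(\bar D)$. Schauder theory gives $u\in C^\infty(\bar D)$.

Conversely, let $u\in C^2(\bar D)$. On $\partial D$ we have $u_{xx}-\kappa I\in\Gamma$ for small $\kappa>0$. By \eqref{hess}, for large $t$ the matrix in \eqref{TP} is not smaller than $u_{xx}-\kappa I$. Hence it belongs to $\Gamma$. Theorem \ref{thm3} is proved. \qed

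\begin{proof}[Proof of Corollary \ref{cor}]
The polynomial $P(w)=w_{11}\cdots w_{dd}$ is complete and hyperbolic, and $\Gamma=\{w:\,w_{ii}>0\text{ for all }i\}$. To check \eqref{TP} we must show that
\begin{equation}\label{tang}
\phi_{x^ix^i}+v\psi_{x^ix^i}>0\quad\text{at the points of $\partial D$ where }\psi_{x^i}=0 .
\end{equation}

Fix $i$. Let $U$ be equal to $\phi$ on $\partial D$ and affine on each chord of $D$ parallel to the $x^i$-axis. We claim that $U\in C^\infty(\bar D)$. Since $\psi_{x^ix^i}<0$, every chord meets $\partial D$ transversally at both ends. By the implicit function theorem, $U$ is smooth except possibly at the points in \eqref{tang}. Near such a point the chords are short, and the Malgrange division theorem \cite{Mal} gives
$$
\phi=Q\psi+c_0+c_1x^i ,
$$
where $Q,c_0,c_1$ are smooth and $c_0,c_1$ are independent of $x^i$. So $U=c_0+c_1x^i$ there, which proves the claim.

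For small $\eta>0$, the function $U^\eta=U-\eta\psi$ has bounded second derivatives, and $0<U^\eta_{x^ix^i}\le K\eta$. Hence $P(U^\eta_{xx})\le N\eta\le g^d$, and $U^\eta$ is a supersolution. Write $U^\eta=\phi+V\psi$. By comparison, $v\le V$. At the points in \eqref{tang} this gives
$$
\phi_{x^ix^i}+v\psi_{x^ix^i}\ge\phi_{x^ix^i}+V\psi_{x^ix^i}=U^\eta_{x^ix^i}>0 . \qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{thm4}}\label{examples}

In this section the coordinates in $\bR^3$ are $(x,y,z)$, and $r^2=x^2+y^2$. The operators $\nabla$ and $\Delta$ act in $(x,y)$ only. The data are understood to be cut off far from $D$.

\subsection{A singularity on the boundary}
The polynomial $P(w)=(w_{11}+w_{22})w_{33}$ is complete and hyperbolic, and $\Gamma=\{w_{11}+w_{22}>0,\ w_{33}>0\}$. Put $\epsilon=\eta/8\le1/16$ and
$$
q=z+xy-\epsilon r^2,\qquad \psi=q-r^4-z^2,\qquad \phi=6\eta^{-1}(r^4+z^2).
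$$
In $D=\{\psi>0\}$ we have $(r^2-\frac14)^2+(z-\frac12)^2<\frac5{16}$, so $D$ is bounded. The function $\psi$ has three critical points. They lie on a segment of the line $\{x=y,\ z=1/2\}$ on which $\psi\ge1/4$. Hence $D$ is connected and has analytic boundary. It is strictly $P$-convex because $\Delta\psi\le-4\epsilon$ and $\psi_{zz}=-2$.

Let $S=q+r^2/4$ and $W=qS^\eta$. In $D$ we have $0<q\le S<2$, and
$$
W_{zz}=\eta S^{\eta-2}\big(2S-(1-\eta)q\big)\ge\eta S^{\eta-1},
$$
$$
\Delta W=-4\epsilon S^\eta+\eta S^{\eta-1}\Big[2\nabla q\cdot\nabla S-(1-\eta)\frac qS|\nabla S|^2+(1-4\epsilon)q\Big].
$$
Since $|\nabla q|\ge(1-2\epsilon)r$ and $|\nabla S-\nabla q|=r/2$,
$$
2\nabla q\cdot\nabla S-|\nabla S|^2=|\nabla q|^2-r^2/4\ge r^2/2 .
$$
So the bracket is at least $3S/4$, and $\Delta W\ge\eta S^\eta/4$. Therefore
$$
\Delta W\cdot W_{zz}\ge\eta^2S^{2\eta-1}/4\ge\eta^2/8 .
$$
Thus $3\eta^{-1}W$ is a subsolution of \eqref{eqP} both for $g=1$ and for $g=0$. On $\partial D$ we have $q=r^4+z^2$, so that $3\eta^{-1}W\le\phi$. By comparison,
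\begin{equation}\label{lower}
u(0,0,z)\ge3\eta^{-1}z^{1+\eta},\qquad 0<z<1 .
\end{equation}

On the other hand, $u=\phi+v\psi$ with $v$ continuous in $\bar D$. Hence, as $\tau\downarrow0$,
$$
\tau^{-2}u(\tau x,\tau y,\tau^2z)\to v(0)\,q
$$
locally uniformly in $\{q>0\}$. The inequality $\Delta u\ge0$ passes to the limit, and $\Delta q<0$. So $v(0)\le0$. Together with \eqref{lower} this gives $u_z(0)=v(0)=0$. Since $u(0)=0$, \eqref{lower} shows that $u\notin C^{1,\alpha}(\bar D)$ for $\alpha>\eta$. Assertion (i) is proved.

\subsection{A singularity in the interior}
Let $\beta=1.005$. For a small $\epsilon>0$, chosen below, let
$$
L_1=3\partial_x^2+\partial_y^2-\epsilon\partial_x\partial_y,\qquad
L_2=\partial_x^2+3\partial_y^2-\epsilon\partial_x\partial_y .
$$
Consider the equation
\begin{equation}\label{eqint}
\min_{0\le s\le1}\min\{L_1u+(y-sx)^2,\ L_2u+(x-sy)^2\}=0 .
\end{equation}
In the quadrant $Q=\{x>0,\ y>0\}$ it reads
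$$
\min\{L_1u+(y-x)_+^2,\ L_2u+(x-y)_+^2\}=0 .
$$

Let $\chi$ be a smooth convex nondecreasing function of superlinear growth which vanishes exactly on $(-\infty,4]$. Put
$$
\psi=z+xy-\chi(r^2+z^2).
$$
Then $L_j\psi\le-\epsilon$. By Sard's theorem, after multiplying $\chi$ by a suitable constant we have $\psi_x\ne0$ on $\{\psi=0\}$. Let $D$ be the component of $\{\psi>0\}$ containing $(0,0,1)$. Take a smooth $\phi\ge0$ which vanishes for $x+y\ge0$ and is at least $\sup_D|xy|^\beta$ for $x+y\le-1$. We shall find $x_0>0$ such that, for small $|z|$,
\begin{equation}\label{goal}
u(x_0,x_0,z)=0\ \ \text{if }z\le0,\qquad u(x_0,x_0,z)\ge cz^{1.9}\ \ \text{if }z>0 .
\end{equation}
This clearly rules out semiconcavity near $(x_0,x_0,0)$.

Equation \eqref{eqint} contains no derivatives in $z$. Adding a large multiple of $(z-z_0)^2$ to the test functions, we see that $u$ solves it in every slice $z=z_0$, where it is uniformly elliptic. Also $u\ge0$, since $0$ is a subsolution.

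For $z\le0$ the slice of $D$ lies in $Q\cup(-Q)$. In its part in $Q$ we have $\max_jL_ju\ge0$, and $u=0$ on the boundary of this part. So $u=0$ there, which is the first half of \eqref{goal}.

For the second half we need two barriers. For $0\le y\le x$ put
$$
H=-\operatorname{Im}(\sqrt3\,x+iy)^{-4},\qquad h=-\operatorname{Im}(x/\sqrt3+iy)^{-1}.
$$
Let $\rho e^{i\vartheta}$ denote the complex number in parentheses. For $H$ we have $0\le\vartheta\le\pi/6$, and with $\epsilon=0$
$$
H=\rho^{-4}\sin4\vartheta,\qquad L_1H=160\rho^{-6}\sin6\vartheta\ge0,\qquad L_2H=0 .
$$
For $h$ we have $0\le\vartheta\le\pi/3$, and with $\epsilon=0$
$$
h=\rho^{-1}\sin\vartheta,\qquad L_1h=0,\qquad L_2h=-\tfrac{16}3\rho^{-3}\sin3\vartheta\ge-N(x-y)r^{-4}.
$$
On the diagonal $H_x=H_y$ and $h_x=h_y$. So both functions extend by symmetry to $C^2$ functions in $\bar Q\setminus\{0\}$. Their gradients do not vanish, and $H$ and $h$ are comparable to $xyr^{-6}$ and $xyr^{-3}$, respectively.

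If $a_j$ is the coefficient matrix of $L_j$ and $U>0$, then
$$
L_jU^\beta=\beta U^{\beta-2}\big(UL_jU+(\beta-1)\,a_j\nabla U\cdot\nabla U\big).
$$
By homogeneity, we can therefore fix $\epsilon>0$ so small that:
\begin{itemize}
\item[(a)] $L_j(xy)^\beta\ge0$ in $-Q$ and $L_jH^\beta\ge0$ in $Q$, for $j=1,2$;
\item[(b)] in $Q\cap\{y\le x\}$ we have $L_1h^\beta\ge0$ and $L_2h^\beta\ge-Nr^{-\beta-2}$, and $L_2h^\beta\ge0$ where $x-y\le cr$.
\end{itemize}
By (b) and symmetry, there is $c_0>0$ such that for $\Lambda>0$ the function $\Lambda h^\beta$ is a subsolution of \eqref{eqint} in the part of $Q$ where $\Lambda r^{-\beta}\le c_0r^4$.

Fix a small $z>0$. The slice of $D$ contains the disc $\{r^2<2z\}$ and the set $Q\cap\{r\le1\}$. We estimate $u$ from below in three steps.

{\em Step 1.} At the boundary points of the slice which lie in $-Q$ we have $\chi>0$, and hence $x+y\le-1$. By (a) and comparison, $u\ge(xy)^\beta$ in the part of the slice in $-Q$. Since $u\ge0$ and $\min_jL_ju\le0$, the weak Harnack inequality \cite[Chapter 4]{CC} in the disc $\{r^2<2z\}$ gives
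$$
u\ge cz^\beta\qquad\text{for }r^2\le z .
$$

{\em Step 2.} Let $N$ be larger than $H^\beta$ and $h^\beta$ on $\{r=1\}$. By (a), Step 1 and comparison, with a smaller $c$,
$$
u\ge cz^{3\beta}(H^\beta-N)\qquad\text{in }Q\cap\{\sqrt z<r<1\}.
$$

{\em Step 3.} Put $r_1=z^{0.37}$ and $\Lambda=c_1(z/r_1)^{3\beta}=c_1z^{1.89\beta}$, where $c_1>0$ is small. Since $H\ge cr^{-3}h$ and $z^{3\beta}=o(\Lambda)$, Step 2 gives $u\ge\Lambda(h^\beta-N)$ on $Q\cap\{r=r_1\}$. The same inequality holds on the axes and on $\{r=1\}$. For $r\ge r_1$ and small $z$,
$$
\Lambda r^{-\beta}\le c_1z^{1.52\beta}\le c_0z^{1.48}\le c_0r^4 ,
$$
so $\Lambda(h^\beta-N)$ is a subsolution there. Hence $u\ge\Lambda(h^\beta-N)$ in $Q\cap\{r_1<r<1\}$.

Finally, fix $x_0\in(0,1/2)$ with $h^\beta(x_0,x_0)>2N$. Since $1.89\beta<1.9$, we obtain \eqref{goal}. Theorem \ref{thm4} is proved. \qed

\end{document}
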